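\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem*{remn}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
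\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Normal forms of \'etale endomorphisms]
{Normal forms of \'etale endomorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the \'etale endomorphisms of all compact K\"ahler manifolds,
uniruled ones included, up to finite \'etale covers.
Each of them comes from an automorphism and an isogeny of a family of
complex tori, twisted by commuting vector fields.
Conversely, every such twist is K\"ahler.
No conjecture of minimal model theory is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, manifolds are complex and connected unless stated otherwise.
Nakayama and Zhang \cite{NZ} analysed \'etale endomorphisms of projective
manifolds by means of the Iitaka, Albanese and maximal rationally connected
fibrations. Granting the good minimal model conjecture, they were led to two
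building blocks: endomorphisms of abelian varieties, and nearly \'etale
rational endomorphisms of weak Calabi-Yau varieties.
Their reductions pass through birational models and do not say how to
rebuild the endomorphism from the blocks (cf.\ \cite[\S 1.5]{NZ}).

The purpose of this paper is to replace these reductions by a biregular
normal form, valid for every compact K\"ahler manifold.
It has three ingredients:
\begin{enumerate}
\item[(a)] an automorphism $g$ of a compact K\"ahler manifold $Z$;
\item[(b)] an isogeny $M$, lying over $g$, of a family of complex tori on $Z$;
\item[(c)] commuting vector fields $\theta$ on $Z$, parametrized by the Hodge
bundle of the family.
\end{enumerate}
The last ingredient governs the uniruled case, which is our main concern.
Theorem A says that every \'etale endomorphism arises from such data, and
Theorem B says that all such data occur.

\subsection{The models}\label{ss:models}

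Let $Z$ be a compact K\"ahler manifold with universal cover $\tZ$ and
fundamental group $\Gamma_0$. A polarized family of complex tori
$A\to Z$ with a zero section is given by a lattice $\Lambda$ in a real
symplectic vector space $(V,\sigma)$, a representation
$\rho\colon\Gamma_0\to\GL(\Lambda)$ preserving $\sigma$, and an equivariant
holomorphic period map $\cP\colon\tZ\to\fS$.
Here $\fS$ is the Siegel space of complex structures on $V$ compatible with
$\sigma$. Let $\cH_z\subset V_\C$ be the $(-i)$-eigenspace of $\cP(z)$.
These spaces form a holomorphic vector bundle $\cH$ on $Z$, and the fibers of
$A$ are the tori $V_\C/(\cH_z+\Lambda)$.
A holomorphic section of $\cH$ over $\tZ$ is called \emph{basic} if it is the
pullback by $\cP$ of a section of the corresponding bundle on $\fS$.
Basic sections generate $\cH$.

\begin{dfn}\label{dfn:datum}
A \emph{datum} $\cD$ is a family $A\to Z$ as above together with the following.
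\begin{enumerate}
\item An automorphism $g$ of $Z$, a lift $\tilde g$ to $\tZ$, and an injective
endomorphism $M$ of $\Lambda$ such that
\[
M\rho(\gamma)=\rho(\tilde g\gamma\tilde g^{-1})M,\qquad M\cH_z=\cH_{\tilde gz},
\]
and such that no eigenvalue of $M$ is an algebraic unit.
\item A homomorphism $\theta\colon\cH\to T_Z$ such that
\[
d\tilde g(\theta u)=\theta(Mu),\qquad d\cP\circ\theta=0,\qquad
[\theta u_1,\theta u_2]=0
\]
for all $u\in\cH$ and all basic sections $u_1,u_2$.
\end{enumerate}
The datum is \emph{projective} if $Z$ is projective and $\sigma$ is rational.
\end{dfn}

For a basic section $u$, the Hodge norm of $u$ is constant along the flow of
$\theta u$. Since $Z$ is compact, this flow is complete. Its time-one value
$e^{\theta u}z$ depends only on $z$ and $u(z)$. On $V_\C\times\tZ$ we impose
the relation
\[
(v+u,\,z)\sim(v,\,e^{\theta u}z)\qquad(u\in\cH_z).
\]
The classes are the leaves of a holomorphic foliation. As
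$V_\C=V\oplus\cH_z$, each leaf meets $V\times\tZ$ exactly once, transversally.
Hence the leaf space is a complex manifold, diffeomorphic to $V\times\tZ$.
Its quotient by $\Lambda\rtimes\Gamma_0$ is a compact complex manifold
$X(\cD)$. The map $(v,z)\mapsto(Mv,\tilde gz)$ induces an \'etale endomorphism
$f_\cD$ of $X(\cD)$ of degree $|\det M|$.

If $\theta=0$, then $X(\cD)=A$. In general, $X(\cD)$ is obtained from the
universal vector extension of $A$, whose fibers are $V_\C/\Lambda$, by dividing
by a twisted action of $\cH$.

\subsection{The classification}

\begin{thmA}
Let $f$ be an \'etale endomorphism of a compact K\"ahler manifold $X$.
Then there are a datum $\cD$ and a finite \'etale covering $\tau$ making the
following diagram commute\emph{:}
\[
\begin{CD}
X(\cD) @>{f_\cD}>> X(\cD)\\
@V{\tau}VV @VV{\tau}V\\
X @>{f}>> X.
\end{CD}
\]
If $X$ is projective, then $\cD$ can be taken projective.
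If $X$ is not uniruled, then one can take $\theta=0$.
\end{thmA}

\begin{remn}
\begin{enumerate}
\item Neither a birational modification of $X$ nor an iteration of $f$ is needed.
\item Automorphisms correspond to $V=0$. They are one of the building blocks,
and we say nothing further about them.
\item We use the fact that a non-uniruled compact K\"ahler manifold has
pseudo-effective canonical bundle. This is \cite{BDPP} in the projective case
and \cite[Theorem 1.1]{Ou} in general.
\end{enumerate}
\end{remn}

\begin{exam}
Take $Z=\mathbb{P}^1$ with affine coordinate $w$, the constant family
$\C/\Lambda$, $\theta=\partial/\partial w$, an integer $M=m\geq2$, and
$g(w)=mw$. Then $X(\cD)$ is the quotient of $\C\times\mathbb{P}^1$ by the maps
$(v,w)\mapsto(v+\lambda,w+\bar\lambda)$, $\lambda\in\Lambda$.
This is the Atiyah ruled surface. Its finite \'etale covers have the same form.
None of them is an elliptic fibration, because the complement of the
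anticanonical curve $2\{w=\infty\}$ is isomorphic to $(\C^*)^2$.
So $\theta$ cannot be omitted from Theorem A.
\end{exam}

\subsection{The converse}

\begin{thmB}
For every datum $\cD$, the manifold $X(\cD)$ is K\"ahler.
It is projective if $\cD$ is projective.
\end{thmB}

Thus, up to finite \'etale covers, the pairs $(X(\cD),f_\cD)$ are exactly the
\'etale endomorphisms of compact K\"ahler manifolds. The same holds in the
projective category. Rescaling $\theta$ gives the following.

\begin{corC}
Let $f$ be an \'etale endomorphism of a compact K\"ahler manifold $X$.
Then $f$ lifts to a finite \'etale cover $X'$ such that $(X',f)$ deforms,
through compact K\"ahler manifolds with \'etale endomorphisms, to a family of
complex tori $A\to Z$ with an isogeny lying over an automorphism of $Z$.
The two endomorphisms are smoothly conjugate.
In particular, $X'$ is diffeomorphic to a torus bundle over $Z$, it has the
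Hodge numbers of $A$, and $\pi_1(X')\simeq\Lambda\rtimes\pi_1(Z)$.
\end{corC}

\subsection{Earlier work and the method}

Projective threefolds with $\kappa\geq0$ and a non-isomorphic endomorphism were
classified by Fujimoto and Nakayama \cite{F02,FN}, and non-algebraic K\"ahler
threefolds by H\"oring and Peternell \cite{HP}.
For uniruled projective manifolds, ruled surfaces are treated in \cite{Na}, and
\'etale endomorphisms of threefolds in a series of four papers of Fujimoto,
from \cite{F18} to \cite{F25}. The Atiyah surface plays a central role there.
In arbitrary dimension, \cite[Theorem C]{NZ} descends $f$ to the base of the
maximal rationally connected fibration, but does not describe $X$ over this
base. Van Limbeek \cite{vL} proved that a torus factor splits off a finite
cover of $X$ under the assumption that all iterates of $f$ are Galois.
A proof of log abundance has recently been announced \cite{OAI}; we make no use
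of it.

The idea of taking the closure of the deck transformations of all iterates of
$f$ is due to van Limbeek \cite{vL} in the Galois case. We apply it on the
universal cover, where the Lie theory is in the spirit of \cite{FW}.
The main point is to show that the closure acts properly.
On the non-uniruled base $Y$ of $X$, this follows from estimates of
Ko{\l}odziej and Chern--Lu. The orbits are then identified with the help of a
result of Demailly \cite{De} on multivector fields, which is used in a similar
way in \cite{LPT}. On $X$ itself there is no positively curved volume form to
start from. Instead, we lift the torus action from $Y$ to the general fibers,
and extend it across the remaining divisors by a Levi type argument
(cf.\ \cite{Iv}).

\subsection*{Organization of the paper}
Section~\ref{s:unit} contains two arithmetic lemmas.
Section~\ref{s:psef} prepares what we need on the base $Y$.
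The uniruled case and the proof of Theorem A occupy Section~\ref{s:uni}.
Theorem B and Corollary C are proved in Section~\ref{s:conv}.

\subsection*{Notation and terminology}
A \emph{unit} is a unit of the ring of algebraic integers.
Let $f$ be an \'etale endomorphism of degree $d$ of a compact K\"ahler manifold.
We write $\Gamma$ for the deck group of the universal cover, fix a lift $F$ of
$f$ to that cover, and put
\[
\varphi(\gamma)=F\gamma F^{-1},\qquad \Gamma_j=F^{-j}\Gamma F^j,\qquad
\Gamma_\infty=\bigcup\nolimits_j\Gamma_j .
\]
Then $\varphi(\Gamma)$ has index $d$ in $\Gamma$, and
$\Gamma\subset\Gamma_1\subset\Gamma_2\subset\cdots$.
Any form pulled back by $f^j$ is $\Gamma_j$-invariant.
Since $f_*f^*=d$, the map $f^*$ is bijective on complex cohomology.
Hence, for a K\"ahler form $\omega$, the form $d^{-j}(f^j)_*\omega$ is K\"ahler
and
\begin{equation}\label{eq:desc}
[\omega]=(f^j)^*\bigl[d^{-j}(f^j)_*\omega\bigr].
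\end{equation}

\section{Unit eigenvalues}\label{s:unit}

\begin{lem}\label{lem:dense}
Let $\varphi$ be a surjective endomorphism of a compact abelian Lie group $T$.
If $\bigcup_j\ker\varphi^j$ is dense, then $T$ is connected and $d\varphi$ has
no unit eigenvalue.
\end{lem}

\begin{proof}
The dual map $\hat\varphi$ on the character group $L$ is injective, and density
means that $\bigcap_j\hat\varphi^jL=0$. This intersection contains every
subgroup on which $\hat\varphi$ is bijective. The torsion subgroup is one such
subgroup. So is $\ker p(\hat\varphi)$ for any monic $p\in\Z[t]$ with
$p(0)=\pm1$.
\end{proof}

\begin{lem}\label{lem:H1}
Let $\Pi$ be a finitely generated group with an automorphism $\varphi$, and let
$\rho\colon\Pi\to\GL(L)$ be a representation on a lattice $L$.
Let $M$ be an injective endomorphism of $L$ without unit eigenvalues such that
$M\rho(\gamma)=\rho(\varphi\gamma)M$.
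Then the operator $\Theta(c)=M\circ c\circ\varphi^{-1}$ on $H^1(\Pi,L_\Q)$ has
no unit eigenvalue.
\end{lem}

\begin{proof}
By the long exact sequence, we may assume that $L_\Q$ is irreducible under the
group generated by $\rho(\Pi)$ and $M$. As $\rho(\Pi)$ is normal in this group,
$L_\Q$ is a semisimple $\Pi$-module. So the algebra
$R=\operatorname{End}_\Pi(L_\Q)$ is semisimple, and it is normalized by $M$.
Let $H\subset H^1(\Pi,L_\Q)$ be the rational subspace belonging to the unit
eigenvalues of $\Theta$. Let $I\subset R$ be the left ideal of elements that
annihilate $H$. It is normalized by $M$.

Choose a prime $\ell$ dividing $\det M$ and consider the Fitting decomposition
\[
L\otimes\Z_\ell=L^0\oplus L^+,\qquad
L^0=\bigcap\nolimits_jM^j(L\otimes\Z_\ell),\qquad
L^+=\{x\mid M^jx\to0\}\neq0.
\]
Both summands are $\Pi$-stable, because $M^j\rho(\gamma)=\rho(\varphi^j\gamma)M^j$.
The projection $e$ onto $L^+$ therefore lies in $R\otimes\Q_\ell$, and it
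commutes with $\Theta$. On $H^1(\Pi,L^+)$ the operator $\Theta$ is topologically
nilpotent. Hence $e$ annihilates $H\otimes\Q_\ell$, and so $I\neq0$.

The common kernel of $I$ in $L_\Q$ is thus a proper subspace, stable under
$\Pi$ and $M$. It must be zero. Since $I$ is generated by an idempotent, we get
$1\in I$, that is, $H=0$.
\end{proof}

\section{The case of pseudo-effective canonical bundle}\label{s:psef}

In this section, $f$ is an \'etale endomorphism of degree $d$ of a compact
K\"ahler manifold $Y$ of dimension $n$ with $K_Y$ pseudo-effective.
We prove the following statement, in the form needed in Section~\ref{s:uni}.

\begin{prop}\label{prop:Y}
There is a real vector group $V\subset\Aut(\tY)$ that acts freely and properly
and is normalized by $\Gamma$ and $F$. Writing $\rho(\gamma)$ and $M$ for the
conjugations by $\gamma$ and $F$ on $V$, one has\emph{:}
\begin{enumerate}
\item $\Lambda=\Gamma\cap V$ is a lattice, $|\det M|=d$, and $M$ has no unit
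eigenvalue. Moreover $\Gamma_j=\Gamma\Lambda_j$ for $\Lambda_j=M^{-j}\Lambda$,
and $\Lambda_\infty=\bigcup\Lambda_j$ is dense in $V$.
\item The orbits of $V$ are complex submanifolds. The induced complex structures
$\cP(y)$ on $V$ are compatible with a $\rho(\Gamma)$-invariant symplectic form
$\sigma$, and $\cP\colon\tY\to\fS$ is holomorphic and $V$-invariant.
If $Y$ is projective, then $\sigma$ can be taken rational.
\item There is a smooth map $a\colon\tY\to V$ whose differential at each $y$ is
complex linear for $\cP(y)$, and such that
\[
a(v\cdot y)=a(y)+v,\qquad a\circ F=Ma,\qquad
a\circ\gamma=\rho(\gamma)a+c(\gamma)
\]
for $v\in V$ and $\gamma\in\Gamma$, where $c(\gamma)\in\Lambda_\Q$.
\end{enumerate}
\end{prop}

Call a volume form \emph{log-psh} if its density in every holomorphic chart is
$e^\psi$ with $\psi$ plurisubharmonic. As $K_Y$ is pseudo-effective, there is a
log-psh volume form $\mu$ of total mass one. Its density is bounded, and
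positive almost everywhere.

\subsection{A uniform estimate}

\begin{lem}\label{lem:est}
For a K\"ahler form $\omega$ on $Y$, there is a constant $C$ such that
$\gamma^*\omega\leq C\omega$ on $\tY$ for all $\gamma\in\Gamma_\infty$.
\end{lem}

\begin{proof}
Normalize $\int\omega^n=1$. All constants below are independent of $j$.
Finite sums of log-psh volume forms are log-psh. Hence
\[
\mu_j=d^{-j}(f^j)^*(f^j)_*\mu=e^{\psi_j}\omega^n
\]
is log-psh of mass one. The $\psi_j$ are $C\omega$-plurisubharmonic, and
$\int\psi_j\,\omega^n\leq0$ by Jensen's inequality. So they are uniformly
bounded above.

By Ko{\l}odziej's theorem \cite{Kz}, the Monge--Amp\`ere equation in a K\"ahler
class, with right-hand side of bounded density and correct mass, has a
continuous solution. This solution is unique up to a constant, and its
oscillation is controlled by the reference metric and the bound on the density.
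Solve the equation in the class $[d^{-j}(f^j)_*\omega]$ with right-hand side
$d^{-j}(f^j)_*\mu$, and pull back by $f^j$. By \eqref{eq:desc}, we obtain a
current $\omega+dd^cu_j$ which is a pullback by $f^j$ and satisfies
$(\omega+dd^cu_j)^n=\mu_j$. Thus the oscillation of $u_j$ is uniformly bounded.

Consider the compact, possibly disconnected, manifold
\[
W_j=\{(x,y)\in Y\times Y\mid f^j(x)=f^j(y)\}
\]
with its two \'etale projections $p_1,p_2$. Put $\omega_i=p_i^*\omega$ and
$v=p_1^*u_j-p_2^*u_j$. Then $\omega_2-\omega_1=dd^cv$, so $v$ is smooth, and
$|v|\leq C$. Both $\omega_i$ are locally isometric to $\omega$.
For $t=\tr_{\omega_2}\omega_1$, the Chern--Lu inequality \cite{Lu} gives
$\Delta_{\omega_2}\log t\geq-B-Bt$, where $B$ depends only on the curvature of
$\omega$. Since $\Delta_{\omega_2}v=n-t$, we have
\[
\Delta_{\omega_2}\bigl(\log t-(B+1)v\bigr)\geq t-B-(B+1)n .
\]
The maximum principle now bounds $t$ uniformly.
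For $\gamma\in\Gamma_j$, pull back by the map $\tY\to W_j$ given by
$y\mapsto(\gamma y,y)$.
\end{proof}

\subsection{The closure of $\Gamma_\infty$}

Let $G$ be the closure of $\Gamma_\infty$ in $\Aut(\tY)$ for the compact-open
topology. Conjugation by $F$ is an automorphism of $G$, still denoted by
$\varphi$.

\begin{lem}\label{lem:Lie}
The group $G$ is a Lie group which acts properly and preserves a K\"ahler form.
Its identity component $N$ is nilpotent, simply connected, and acts freely.
The group $\Lambda=\Gamma\cap N$ is a cocompact lattice in $N$, and
\[
G=\Gamma N,\qquad[\Lambda:\varphi\Lambda]=d,\qquad
\Gamma_j=\Gamma\varphi^{-j}(\Lambda).
\]
The union of the $\varphi^{-j}(\Lambda)$ is dense in $N$. The automorphism
$M=d\varphi$ of $\fn=\operatorname{Lie}N$ has no unit eigenvalue.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:est} and the Arzel\`a--Ascoli theorem, $G$ is locally compact
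and acts properly. So $\Gamma$ is a cocompact lattice in $G$.
Averaging the pullbacks of a K\"ahler form over $\Gamma\backslash G$ gives a
$G$-invariant K\"ahler form. Thus $G$ is a closed group of isometries, hence a
Lie group. As $N$ is open, $\Lambda$ is cocompact in $N$, and
$\Gamma_\infty\cap N=\bigcup\varphi^{-j}(\Lambda)$ is dense in $N$.

The subgroups $\Gamma_jN=\varphi^{-j}(\Gamma N)$ increase with $j$ and all have
the same finite index in $G$. So they are equal, and by density $G=\Gamma N$.
The other two displayed formulas follow by counting indices.

By Zassenhaus' theorem \cite[Theorem 8.16]{Ra}, there is a neighborhood $U$ of
$1$ in $N$ whose intersection with any discrete subgroup lies in a connected
nilpotent Lie subgroup. Hence each $\Gamma_j\cap U$ generates a nilpotent group
of class at most $\dim N$. The union of these groups is dense in $N$, so $N$ is
nilpotent.

Let $\widehat N$ be the universal cover of $N$. The preimage of $\Lambda$ is a
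lattice in $\widehat N$, and it maps to a lattice in the abelianization of
$\widehat N$ \cite[Chapter II]{Ra}. Apply Lemma~\ref{lem:dense} to the quotient
torus. It shows that the eigenvalues of $M$ on $\fn/[\fn,\fn]$ are algebraic
integers and are not units. The eigenvalues on $\fn$ are products of these, so
they are not units either. Now $\pi_1(N)$ is a discrete subgroup of the center
of $\widehat N$ on which $\varphi$ is bijective. Therefore it is trivial.
Then $N$ has no non-trivial compact subgroup, and so it acts freely.
\end{proof}

\subsection{The orbits}

\begin{lem}[cf.\ \cite{De}]\label{lem:Dem}
Let $s$ be a holomorphic $k$-vector field and $\beta$ a closed $k$-form on $Y$.
Let $\alpha$ be the holomorphic form representing the $(k,0)$-part of $[\beta]$.
Then $\int_Y\beta(s)\,\mu$ equals the constant $\alpha(s)$.
\end{lem}

\begin{proof}
View $s$ as a section $\vartheta$ of $\Omega_Y^{n-k}\otimes K_Y^{-1}$.
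Demailly proves in \cite[\S2]{De} that $\partial(e^\psi\vartheta)=0$ for the
local weights $\psi$ of any positively curved singular metric on $K_Y$.
This says that the current $\iota_s\mu$ is closed. So the integral does not
change when $\beta$ is replaced by its harmonic representative.
\end{proof}

From now on, $\omega$ is a $G$-invariant K\"ahler form. We identify
$\xi\in\fn$ with the real vector field it generates. Its $(1,0)$-part
$\xi'=\frac12(\xi-iJ\xi)$ is holomorphic. Likewise, $P\in\bigwedge^k\fn$ defines
a holomorphic $k$-vector field $P'$ on $\tY$.

\begin{lem}\label{lem:orbits}
The group $N$ is abelian, and its orbits are complex submanifolds.
\end{lem}

\begin{proof}
We may assume $N\neq1$. Let $\mathfrak c$ be the last non-zero term of the lower
central series of $\fn$. The group $\Gamma$ acts on $\det\fn$ and on
$\det\mathfrak c$ by signs, as it normalizes $\Lambda$. The common kernel of
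these two characters is $\varphi$-stable and contains $\Lambda$. Passing to the
corresponding cover of $Y$, which does not change $N$, we may assume that both
characters are trivial.

We make two observations. First, let $\eta$ be a closed $N$-invariant $1$-form.
By Cartan's formula, $\eta(\xi)$ is constant for $\xi\in\fn$, and hence $\eta$
vanishes on $[\fn,\fn]$.

Second, let $W\subset\fn$ be a non-zero $G$-stable subspace. Assume that $G$
acts trivially on $\det W$ and that $\omega$ vanishes identically on
$W\times W$. For a basis $\zeta_1,\dots,\zeta_k$ of $W$, put
\[
P_W=\zeta_1\wedge\dots\wedge\zeta_k,\qquad
\beta_W=\iota_{\zeta_1}\omega\wedge\dots\wedge\iota_{\zeta_k}\omega .
\]
Both descend to $Y$, and $\beta_W$ is closed. Moreover $\beta_W(P_W')$ is
$(-i/2)^k$ times the Gram determinant $\det\omega(\zeta_a,J\zeta_b)>0$. Thus
\begin{equation}\label{eq:Gram}
\int_Y\beta_W(P_W')\,\mu\neq0 .
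\end{equation}

\emph{Step}~1. \emph{$N$ is abelian.}
Otherwise $\mathfrak c$ is central and contained in $[\fn,\fn]$.
The first observation, applied to $\iota_\zeta\omega$ for $\zeta\in\mathfrak c$,
shows that $\omega$ vanishes on $\mathfrak c\times\mathfrak c$.
By \eqref{eq:Gram} with $W=\mathfrak c$ and Lemma~\ref{lem:Dem}, there is a
holomorphic form $\alpha$ on $Y$ with $\alpha(\zeta_1,\dots,\zeta_k)\neq0$.
This form is a pullback by every $f^j$, so it is $G$-invariant.
Then $\alpha(\,\cdot\,,\zeta_2,\dots,\zeta_k)$ is a closed $N$-invariant
$1$-form which does not vanish on $\zeta_1\in[\fn,\fn]$. This is a contradiction.

We write $V$ for both $N$ and $\fn$. By the first observation,
$\sigma(\xi,\eta)=\omega(\xi,\eta)$ is a constant $\Gamma$-invariant form on $V$.

\emph{Step}~2. \emph{Let $P\in\bigwedge^kV$ be $\Gamma$-invariant, $k\geq1$.
Let $\beta$ be a closed $k$-form on $Y$ with $\iota_\xi\beta=0$ for all
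$\xi\in V$. Then $\int_Y\beta(P')\,\mu=0$.}

The form $\beta$ comes from the compact orbifold $\tY/G$, on which $F$ induces a
homeomorphism. So $[\beta]$ lies in the sum of the generalized eigenspaces of
$f^*$ for unit eigenvalues. The same then holds for its $(k,0)$-part.
The pairing $(\alpha,P)\mapsto\alpha(P)\in\C$ between holomorphic $k$-forms and
$\Gamma$-invariant $k$-vectors satisfies $(f^*\alpha)(P)=\alpha(MP)$.
Since $M$ has no unit eigenvalue on $\bigwedge^kV$, the claim follows from
Lemma~\ref{lem:Dem}.

\emph{Step}~3. \emph{$\sigma$ is non-degenerate.}
Let $W$ be its kernel. Since $V/W$ is symplectic, $G$ acts trivially on
$\det W$. Also $\iota_\xi\beta_W=0$ for $\xi\in V$.
If $W\neq0$, then \eqref{eq:Gram} contradicts Step~2.

\emph{Step}~4. For a symplectic basis $e_1,f_1,\dots,e_r,f_r$ of $V$, put
\[
P=\sum e_a\wedge f_a,\qquad
\beta=\omega-\sum\iota_{e_a}\omega\wedge\iota_{f_a}\omega .
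\]
These do not depend on the basis, and they satisfy the hypotheses of Step~2.
At a given point $y$, choose the symplectic basis orthogonal for the metric,
with $|e_a|^2=|f_a|^2=\lambda_a$. From $\omega(e_a,f_a)=1$ we get
$\lambda_a\geq1$, with equality only if $Je_a=f_a$ at $y$.
As $V$ lies in the kernel of $\beta$,
\[
\beta(P')=-\tfrac14\sum\beta(Je_a,Jf_a)=\tfrac14\sum(\lambda_a^2-1)\geq0 .
\]
By Step~2 and continuity, this function vanishes identically.
So the orbits are complex.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Y}}

Assertion (1) is contained in Lemmas~\ref{lem:Lie} and \ref{lem:orbits}.
For (2), note that $\cH_y$ is the kernel of the holomorphic bundle map
$V_\C\to T_{\tY}$, $\xi\mapsto\xi'$, which has constant rank. So $\cP$ is
holomorphic. It is $V$-invariant because $V$ is abelian.
The values of $\sigma$ on $\Lambda$ are the periods of $\omega$ on $2$-tori in
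the orbits. They are not changed by averaging over
$\Gamma\backslash G=\Lambda\backslash V$. So they are rational if we start from
a rational K\"ahler class.

For (3), let $\mathcal A$ be the set of smooth maps $a\colon\tY\to V$ such that
$da$ is complex linear, $\gamma^*da=\rho(\gamma)da$ for $\gamma\in\Gamma$, and
$da(\xi)=\xi$ for $\xi\in V$. The orthogonal projection onto the tangent spaces
of the orbits is a $V$-valued $1$-form. It is closed, because its components are
linear combinations of the forms $\iota_\xi\omega$. Its primitives lie in
$\mathcal A$. Thus $\mathcal A$ is a non-empty affine space. Each
$a\in\mathcal A$ defines a cocycle $c_a(\gamma)=a\circ\gamma-\rho(\gamma)a$ with
$c_a|_\Lambda=\id$.

Let $\mathcal N$ be the space of differences of elements of $\mathcal A$, and
put $\Pi=\Gamma/\Lambda=G/V$. Then $\varphi$ induces an automorphism of $\Pi$.
Taking cocycles gives a sequence
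\[
0\to V\to\mathcal N\to H^1(\Pi,V),
\]
where $V$ is the space of constant maps. It is exact. Indeed, suppose that
$b\in\mathcal N$ is $\Gamma$-equivariant. Then $b^*\sigma$ is a semipositive
$(1,1)$-form on $Y$, and it is a multiple of $d\,\sigma(b,db)$. By Stokes'
theorem it vanishes, so $b$ is constant.

The map $\Psi(a)=M^{-1}a\circ F$ is an affine transformation of the
finite-dimensional space $\mathcal A$. Its linear part acts by $M^{-1}$ on $V$
and by $\Theta^{-1}$ on $H^1(\Pi,V)$. By Lemma~\ref{lem:H1}, it does not have
the eigenvalue $1$. Hence $\Psi$ has a fixed point $a$.

The cocycle $c=c_a$ satisfies the rational linear equations $c|_\Lambda=\id$ and
$c\circ\varphi=Mc$. Two solutions differ by a $\Theta$-fixed cocycle of $\Pi$.
Such a cocycle is zero, since $\Theta$ fixes no non-zero cohomology class and no
non-zero coboundary. So the solution is unique, and therefore rational. \qed

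\section{The uniruled case}\label{s:uni}

Now $f$ is an \'etale endomorphism of degree $d$ of an arbitrary compact
K\"ahler manifold $(X,\omega)$ of dimension $n$.

\subsection{An equivariant rational quotient}

The next lemma is a K\"ahler version of \cite[Theorem C]{NZ} with a smooth base.

\begin{lem}\label{lem:MRC}
There are a simply connected manifold $\tY$, acted on by the group generated by
$\Gamma$ and $F$, and an equivariant meromorphic map
$q\colon\tX\dashrightarrow\tY$ such that\emph{:}
\begin{enumerate}
\item $\Gamma$ acts freely and properly on $\tY$. The quotient $Y$ is a compact
K\"ahler manifold with $K_Y$ pseudo-effective, projective if $X$ is.
\item The graph of $q$ is proper over $\tY$ with connected fibers, and $q$ is a
proper holomorphic submersion over a dense Zariski-open subset of $\tY$.
\end{enumerate}
If $X$ is not uniruled, then $q$ is the identity.
\end{lem}

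\begin{proof}
The maximal rationally connected fibration of $X$ is almost holomorphic
\cite{Ca92}. Its base is not uniruled by \cite{GHS}, which applies because the
preimage of a general rational curve is Moishezon \cite{Ca81}.
The general fibers are simply connected, so they lift to $\tX$.
Let $\mathcal Y$ be the irreducible component of the space of compact cycles of
$\tX$ which contains these lifts. A very general lift is an equivalence class
for connectedness by chains of rational curves. Hence $\mathcal Y$ is stable
under $\Gamma$ and $F$.

The cycles in $\mathcal Y$ are connected and have constant volume. So $\Gamma$
acts properly and, by Bishop's theorem, cocompactly on $\mathcal Y$.
The quotient $\mathcal Y/\Gamma$ is finite over a component of the cycle space
of $X$, and therefore it is K\"ahler \cite{Va}.
Let $\tY\to\mathcal Y$ be the functorial resolution \cite{BM}, and let $q$ be
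the induced map. Then (2) holds, and $\tY$ is simply connected because $\tX$ is.
The quotient $Y=\tY/\Gamma$ is K\"ahler and has at most quotient singularities.

For a resolution $Y_1\to Y$, the natural maps
$\pi_1(X)\to\pi_1(Y_1)\to\pi_1(Y)$ are isomorphisms by
\cite[Theorems 5.2 and 7.8]{Ko} (see also \cite[Lemma 5.3]{NZ}).
Suppose that $\gamma\in\Gamma$ fixes a point $y$ of $\tY$. Join a base point
$y_0$ to $y$ by a path, and continue from $y$ to $\gamma y_0$ along the
$\gamma$-image of that path. The resulting loop in $Y$ represents $\gamma$ and
is null-homotopic. Hence $\gamma=1$, and $Y$ is smooth.

Finally, $K_Y$ is pseudo-effective by \cite{BDPP,Ou}. If $X$ is projective, then
$Y$ is Moishezon and K\"ahler, hence projective.
\end{proof}

The map $F$ induces an \'etale endomorphism of $Y$ of degree $d$, with the same
group $\Gamma_\infty$. Apply Proposition~\ref{prop:Y} to it and keep the
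notation. The dense subgroup $\Lambda_\infty$ of $V$ is contained in
$\Gamma_\infty$, so it also acts on $\tX$. Our task is to extend this action
to $V$.

The tori with periods $\cP(y)$ are covered by the vector bundle $V_\C/\cH$ over
$\fS$. Its total space is Stein, and is diffeomorphic to $V\times\fS$.
Since $da$ is complex linear, the map $(a,\cP)$ from $\tY$ to this total space
is holomorphic. A meromorphic map from a manifold to a Stein manifold is
holomorphic. So the composite with $q$ is a holomorphic map
\begin{equation}\label{eq:aP}
(a,\cP)\colon\tX\to V_\C/\cH ,
\end{equation}
which has the same transformation rules under $\Gamma$ and $F$ as on $\tY$.

Put
\[
X^\Lambda=\tX/\Lambda,\qquad K_j=\Lambda_j/\Lambda,\qquad K=\bigcup K_j .
\]
The torsion abelian group $K$ acts freely on $X^\Lambda$. Since
$\Gamma_j=\Gamma\Lambda_j$, each $K_j$-orbit maps bijectively onto a fiber of
$f^j$. By \eqref{eq:desc}, the form $k^*\omega-\omega$ is exact for $k\in K$.
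Moreover,
\begin{equation}\label{eq:avg}
\frac1{|K_j|}\sum_{k\in K_j}k^*\omega
\quad\text{is the pullback of a K\"ahler form on $X$ of class $[\omega]$.}
\end{equation}

\subsection{The general fibers}

Let $B=\tY/V$. It is a complex manifold, and $\tY/\Lambda\to B$ is a smooth
family of tori. The analytic subset of $\tY$ over which $q$ fails to be a proper
holomorphic submersion is $\Lambda_\infty$-invariant, hence $V$-invariant.
So we obtain a proper submersion
\[
p\colon X^\circ\to B^\circ
\]
with connected fibers $X_b$, where $X^\circ\subset X^\Lambda$ and
$B^\circ\subset B$ are dense Zariski-open subsets. The group $K$ acts on
$X^\circ$ over $B^\circ$.

We also remove from $B^\circ$ the analytic subset of $B$ where some direct image
$R^i$ of the relative tangent sheaf of the graph of $X^\Lambda\dashrightarrow B$
is not locally free. Then the spaces $H^0(X_b,T_{X_b})$ form a vector bundle
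$\mathfrak g$ on $B^\circ$.

\begin{lem}\label{lem:generic}
The closure $T$ of $K$ in $\Aut(X^\circ)$ is a compact abelian Lie group.
\end{lem}

\begin{proof}
Fix $b\in B^\circ$.

\emph{Step}~1. \emph{$K$ is relatively compact in $\Aut(X_b)$.}
It lies in the stabilizer $H$ of the K\"ahler class, which is a Lie group with
finitely many components \cite{Fk,Li}. Let $H_c\subset H$ be a maximal compact
subgroup. Every finite subgroup of $H$ is conjugate into $H_c$, and the action
of $H_c$ on $H/H_c$ is diffeomorphic to a linear action
\cite[Chapter XV, Theorem 3.1]{Ho}. So the fixed loci of the $K_j$ in $H/H_c$
form a decreasing sequence of non-empty closed connected submanifolds.
For dimension reasons this sequence stabilizes. Hence $K$ fixes a point of
$H/H_c$.

Let $T_b$ be the identity component of the closure of $K$ in $\Aut(X_b)$.
It is a compact torus, and $K\cap T_b$ has finite index in $K$.

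\emph{Step}~2. \emph{Logarithms.}
The groups $\Aut(X_{b'})$ form an open subspace of the relative Douady space of
$X^\circ\times_{B^\circ}X^\circ$. Its fibers over $B^\circ$ are smooth of
dimension $\operatorname{rank}\mathfrak g$. So its embedding dimension is at
most the dimension of the total space of $\mathfrak g$.
The exponential map from that total space is an immersion at $(b,0)$, and is
therefore a local isomorphism there.

Choose $k_1,\dots,k_s\in K\cap T_b$ close to the identity, such that their
logarithms form a basis of $\operatorname{Lie}T_b$. Over a small connected
neighborhood $U$ of $b$, we can write $k_i=\exp\xi_i$ with small holomorphic
sections $\xi_i$ of $\mathfrak g$.
For $k\in K$, the section $k_*\xi_i$ is another logarithm of $k_i$, with the
same value at $b$. Hence $k_*\xi_i=\xi_i$ near $b$, and so on all of $U$.
In particular $\exp(\operatorname{ad}\xi_l)$ fixes $\xi_i$. As $\xi_l$ is small,
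this gives $[\xi_l,\xi_i]=0$.

\emph{Step}~3. The $k_i$ have finite order. So the real flows of the $\xi_i$
define an action of a compact torus $T_U$ on $p^{-1}(U)$. This action commutes
with $K$, and $T_U\to T_b$ is a finite covering.
Given $k\in K\cap T_b$, choose $t\in T_U$ of finite order which agrees with $k$
on $X_b$. Then $kt^{-1}$ has finite order, is defined over $U$, and is the
identity on $X_b$. Its differential at a point of $X_b$ is unipotent, hence
trivial. So $kt^{-1}=\id$.

Thus the closure of $K$ in $\Aut(p^{-1}(U))$ is a compact Lie group.
Since $b$ was arbitrary, $T$ is compact. By the identity theorem, $T$ embeds in
$\Aut(p^{-1}(U))$.
\end{proof}

Let $\ft=\operatorname{Lie}T$. Its elements are commuting holomorphic vector
fields on $X^\circ$, tangent to the compact fibers of $p$. Hence $\ft_\C$ acts
holomorphically on $X^\circ$.

\subsection{Extension of the action}

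Let $\DD$ be the unit disc and $\DD^*=\DD\setminus\{0\}$.
The following is a variant of Levi's extension theorem (cf.\ \cite[\S1]{Iv}).

\begin{lem}\label{lem:Levi}
Let $Q\subset\C^s\times\C^m$ be open, with
$\Sigma=Q\cap(\R^s\times\C^m)$ non-empty. Let $\Phi\colon Q\times\DD^*\to X$ be
holomorphic. Suppose that $\Phi(w,\cdot)$ extends holomorphically to $\DD$ for
almost every $w\in\Sigma$. Then $\Phi$ extends holomorphically to $Q'\times\DD$
for some open set $Q'\subset Q$ meeting $\Sigma$.
\end{lem}

\begin{proof}
The graph of a holomorphic map $\DD\to X$ has a Stein neighborhood $\mathcal U$
in $\DD\times X$ \cite{Si}. This neighborhood contains the graphs over
$\{|z|\leq1/2\}$ of all nearby maps. The space of holomorphic maps $\DD\to X$ is
second countable. So one such $\mathcal U$ contains the graphs over
$\{|z|\leq1/2\}$ of the extensions of $\Phi(w,\cdot)$, for all $w$ in a set
$\Sigma'\subset\Sigma$ of positive outer measure.
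Choose $w_0\in\Sigma'$ such that every neighborhood of $w_0$ meets $\Sigma'$ in
a set of positive outer measure. Embed $\mathcal U$ as a closed submanifold of
an affine space.

For $w$ in a small ball $Q'$ around $w_0$ and $z$ near the circle $|z|=1/2$, the
point $(z,\Phi(w,z))$ lies in $\mathcal U$. Expand its coordinates in Laurent
series in $z$. The coefficients of negative index are holomorphic on $Q'$ and
vanish on $\Sigma'\cap Q'$. A non-zero holomorphic function on $Q'$ vanishes
only on a null set of $\Sigma$, so these coefficients are zero.
The resulting extension takes values in $\mathcal U$ by the identity theorem.
\end{proof}

\begin{lem}\label{lem:extend}
The actions of $T$ and $\ft_\C$ extend to $X^\Lambda$.
\end{lem}

\begin{proof}
\emph{Step}~1. \emph{The vector fields extend.}
Let $D$ be an irreducible divisorial component of $X^\Lambda\setminus X^\circ$.
Near a general point of $D$, take a small coordinate polydisc $E=E'\times\DD$
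which embeds in $X$ and satisfies $E\setminus X^\circ=E'\times\{0\}$. Put
\[
e(t)=\int_{E\cap X^\circ}t^*\omega\wedge\omega^{n-1}\qquad(t\in T).
\]
This function is non-negative and lower semicontinuous. By \eqref{eq:avg}, its
mean value on each $K_j$ is at most $\int_X\omega^n$. The uniform probability
measures on the $K_j$ converge to the Haar measure of $T$. Hence $e$ is
integrable on $T$.

Let $\Phi\colon\ft_\C\times X^\circ\to X$ be the action followed by the
covering map to $X$. By Fubini's theorem, the punctured disc
$z\mapsto\Phi(t,(z',z))$ has finite area for almost every
$(t,z')\in\ft\times E'$. Since $X$ is compact K\"ahler, such a disc extends
across the puncture; one applies Bishop's extension theorem to its graph.
By Lemma~\ref{lem:Levi}, $\Phi$ extends holomorphically to $Q'\times\DD$ for an
open set $Q'\subset\ft_\C\times E'$ meeting $\ft\times E'$.

Choose $(t,z')\in Q'$ with $t\in\ft$ and $\exp t\in K$, which is possible by
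density. The element $\exp t$ is an automorphism of all of $X^\Lambda$.
So $\Phi(t,\cdot)$ is a local biholomorphism at the point $(z',0)\in D$.
For $\xi\in\ft$ and $x\in X^\circ$, we have
\[
\xi_x=\bigl(d_x\Phi(t,\cdot)\bigr)^{-1}
\Bigl(\frac{d}{ds}\Big|_{s=0}\Phi(t+s\xi,x)\Bigr).
\]
The right-hand side is holomorphic near $(z',0)$. Thus $\xi$ extends across one
general point of each $D$. By Hartogs' theorems, it extends to $X^\Lambda$.

\emph{Step}~2. \emph{The extensions are complete.}
The group $\ker\rho$ commutes with $K$, so it preserves the fields $\xi$.
They therefore descend to $\tX/\ker\rho$. They are tangent to the fibers of
\[
\cP\colon\tX/\ker\rho\to\fS ,
\]
because $\cP$ is $K$-invariant. The group $\rho(\Gamma)$ is discrete in
$\operatorname{Sp}(V,\sigma)$. It acts properly on $\fS$ and cocompactly on
$\tX/\ker\rho$. So this map is proper, and $\xi$ and $J\xi$ are complete.
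This extends the actions of $\ft_\C$ and of the identity component of $T$.
The other components of $T$ meet $K$.
\end{proof}

\begin{prop}\label{prop:lift}
The action of $V$ on $\tY$ lifts to an action on $\tX$, which extends to a
holomorphic action of $V_\C$. It is normalized by $\Gamma$ and $F$ through
$\rho$ and $M$. There is a sublattice $\Lambda'\subset\Lambda$ of finite index,
stable under $\rho(\Gamma)$ and $M$, on which this action agrees with the action
by deck transformations.
\end{prop}

\begin{proof}
The lift $F$ induces a map $X^\Lambda\to X^\Lambda$, which is the quotient by
$K_1$. As $T$ commutes with $K_1$, its action descends along this map.
This gives a surjective endomorphism $\varphi$ of $T$ that is induced by $M$ on
$K$ and satisfies $\ker\varphi^j=K_j$. By Lemma~\ref{lem:dense}, $T$ is a torus
and $d\varphi$ has no unit eigenvalue.

The map $q$ induces a surjection $T\to V/\Lambda$, compatible with $\varphi$ and
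$M$, which is injective on $K$. So $\varphi$ is injective on the kernel of this
surjection. It is then an automorphism of that compact Lie group, and has unit
eigenvalues on its Lie algebra. Hence the kernel is finite, and $T=V/\Lambda'$
with $\Lambda'$ of finite index in $\Lambda$.

Thus $V=\ft$ and $V_\C$ act on $\tX$, and $q$ is $V$-equivariant.
An element $\lambda\in\Lambda'$ acts as a deck transformation of
$\tX\to X^\Lambda$. Looking at $\tY$, we see that this deck transformation is
$\lambda$ itself. Finally, $\Gamma$ and $F$ normalize $\Lambda_\infty$, so they
preserve $\ft$. They act on $\ft$ by $\rho$ and $M$, as they do on $\tY$.
The stability of $\Lambda'$ follows.
\end{proof}

\subsection{Proof of Theorem A}

The map \eqref{eq:aP} is $V$-equivariant. Being holomorphic, it is also
$V_\C$-equivariant:
\[
\cP(v\cdot x)=\cP(x),\qquad a(v\cdot x)\equiv a(x)+v\pmod{\cH_x}
\qquad(v\in V_\C).
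\]
In particular, $a\colon\tX\to V$ is a submersion. So $\tZ=a^{-1}(0)$ is a real
submanifold, and the action gives a diffeomorphism $V\times\tZ\to\tX$.
Hence $\tZ$ is connected and simply connected. It is the preimage of the zero
section of $V_\C/\cH$, so it is a complex submanifold. It is preserved by $F$,
since $a\circ F=Ma$. Put
\[
\Gamma'=\{\gamma\in\Gamma\mid c(\gamma)\in\Lambda'\},\qquad
\Gamma_0=\{\gamma\in\Gamma\mid c(\gamma)=0\}.
\]
As $\Gamma$ is finitely generated, $c$ takes values in $\frac1m\Lambda'$ for
some $m$. The group $\Gamma'$ is the stabilizer of $0$ for the affine action of
$\Gamma$ on the finite set $\frac1m\Lambda'/\Lambda'$. So it has finite index.
Since $c|_{\Lambda'}=\id$, we have $\Gamma'=\Lambda'\rtimes\Gamma_0$.

From $c\circ\varphi=Mc$ we get $\varphi(\Gamma')\subset\Gamma'$ and
$\varphi(\Gamma_0)\subset\Gamma_0$. Hence $f$ lifts to $X'=\tX/\Gamma'$, and
\[
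d=[\Gamma':\varphi\Gamma']=|\det M|\cdot[\Gamma_0:\varphi\Gamma_0].
\]
Since $|\det M|=d$, this gives $\varphi(\Gamma_0)=\Gamma_0$.
The quotient $Z=\tZ/\Gamma_0$ is a closed complex submanifold of $X'$. So it is
compact K\"ahler, and projective if $X$ is. The restriction $\tilde g$ of $F$ to
$\tZ$ induces an automorphism $g$ of $Z$.

Now $(\Lambda',\sigma,\rho,\cP)$ define a polarized family of tori over $Z$.
We have $M\cH_x=\cH_{Fx}$, as this holds on $\tY$. So $(\tilde g,M)$ satisfies
Definition~\ref{dfn:datum}\,(1).

For $z\in\tZ$ and $u\in\cH_z$, the orbit $\C u\cdot z$ stays in $\tZ$.
Let $\theta(u)\in T_z\tZ$ be the value at $z$ of the holomorphic vector field
generated by $u$. This defines a holomorphic, $\Gamma_0$-equivariant bundle map
$\theta$. The three conditions of Definition~\ref{dfn:datum}\,(2) hold because
$F$ acts on $V_\C$ by $M$, the map $\cP$ is $V_\C$-invariant, and $V_\C$ is
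abelian. We obtain a datum $\cD$ with $e^{\theta u}z=u\cdot z$.

The holomorphic map
\[
V_\C\times\tZ\to\tX,\qquad(v,z)\mapsto v\cdot z,
\]
is constant on the equivalence classes of Section~\ref{ss:models}, and it
restricts to a diffeomorphism on $V\times\tZ$. Hence it induces an isomorphism
$X(\cD)\simeq X'$, which carries $f_\cD$ to the lift of $f$.

If $X$ is projective, then $\sigma$ can be taken rational by
Lemma~\ref{lem:MRC} and Proposition~\ref{prop:Y}. If $X$ is not uniruled, then
$\tX=\tY$, and $\cH_z$ is the kernel of $V_\C\to T_z\tX$. So $\theta=0$. \qed

\section{K\"ahler metrics on the models}\label{s:conv}

Let $\cD$ be a datum. The pair $(g,M)$ acts by pullback on the cohomology of
$\bigwedge^k\cH^*$, and on that of the local systems $\bigwedge^kV_\C^*$.

\subsection{Two obstructions}

Let $\mathbb W$ be a polarized real variation of Hodge structure on a compact
K\"ahler manifold, with associated bundle $\mathcal W=F^0\mathcal W$.
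By a theorem of Deligne \cite[\S2]{Zu}, the Hodge--de Rham spectral sequence of
$\mathbb W$ degenerates at $E_1$. In particular,
$H^i(\mathbb W_\C)\to H^i(\mathcal W/F^1\mathcal W)$ is surjective.
So the natural maps
\begin{equation}\label{eq:surj}
H^i\bigl(Z,\textstyle\bigwedge^kV_\C^*\bigr)\to
H^i\bigl(Z,\textstyle\bigwedge^k\cH^*\bigr)
\end{equation}
are surjective. Lemma~\ref{lem:H1}, applied to the dual lattice, the transpose
of $M$, and $\gamma\mapsto\tilde g^{-1}\gamma\tilde g$, now shows that $(g,M)^*$
has no unit eigenvalue on $H^1(Z,\cH^*)$. It has none on
$H^0(Z,\bigwedge^2\cH^*)$ either, since this space is a subquotient of
$\bigwedge^2V_\C^*$. On the other hand, all eigenvalues of $g^*$ on $H^{1,1}(Z)$
are units. Therefore \emph{every equivariant linear map from $H^{1,1}(Z)$ to one
of these two spaces is zero}.

\begin{lem}\label{lem:moment}
For every closed $(1,1)$-form $\eta$ on $Z$, there is a smooth section $m$ of
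$\cH^*$ such that
\[
\bar\partial\,m(u)=-\iota_{\theta u}\eta,\qquad
(\theta u_2)\,m(u_1)=(\theta u_1)\,m(u_2)
\]
for all basic sections $u,u_1,u_2$.
\end{lem}

\begin{proof}
The $\cH^*$-valued $(0,1)$-form $u\mapsto\iota_{\theta u}\eta$ is
$\bar\partial$-closed. If $\eta=\partial\bar\partial h$, it equals
$\bar\partial$ of the section $u\mapsto(\theta u)h$. So we get an equivariant
map $H^{1,1}(Z)\to H^1(Z,\cH^*)$, and this map is zero.
Hence the first equation has a solution $m$.

Put $\xi_i=\theta u_i$ and
\[
\kappa(u_1,u_2)=\xi_2\,m(u_1)-\xi_1\,m(u_2).
\]
Since $d\cP\circ\theta=0$, this defines a section of $\bigwedge^2\cH^*$.
It is holomorphic. Indeed, the $\xi_i$ commute and $\eta$ is closed of type
$(1,1)$, so
\[
\bar\partial\kappa(u_1,u_2)
=L_{\xi_1}\iota_{\xi_2}\eta-L_{\xi_2}\iota_{\xi_1}\eta
=-d\bigl(\eta(\xi_1,\xi_2)\bigr)=0 .
\]
Two solutions $m$ differ by a holomorphic section of $\cH^*$. By
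\eqref{eq:surj}, such a section is the restriction of a constant linear form on
$V_\C$. Its value on a basic section is a function of $\cP$, which is killed by
the $\xi_i$. So $\kappa$ depends only on $\eta$.
If $\eta=\partial\bar\partial h$, we may take $m(u)=-(\theta u)h$, and then
$\kappa=0$. Thus $\eta\mapsto\kappa$ is an equivariant map
$H^{1,1}(Z)\to H^0(Z,\bigwedge^2\cH^*)$, and it is zero as well.
\end{proof}

\subsection{Proof of Theorem B}

Identify the universal cover of $X(\cD)$ with $V\times\tZ$. Write $v$ for the
first coordinate, and $\partial_u$ for the constant complex vector field given
by $u\in V_\C$. The slices $\{v\}\times\tZ$ are complex submanifolds.
For $u\in\cH_z$, the defining relation shows that the $(1,0)$-part of
$\partial_u$ is $\theta u$. Hence
\begin{equation}\label{eq:T01}
T^{0,1}X(\cD)=T^{0,1}Z\oplus\{\partial_u-\theta u\mid u\in\cH\}.
\end{equation}

Let $\omega_Z$ be a K\"ahler form on $Z$, and take $m$ from
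Lemma~\ref{lem:moment} with $\eta=\omega_Z$. Restriction is a real isomorphism
$V^*\to\cH_z^*$. So $m$ extends uniquely to a smooth equivariant map
$m\colon\tZ\to V^*$. Then $\langle m,dv\rangle$ is a real $1$-form on $X(\cD)$.
Put
\[
\Omega=\omega_Z+d\langle m,dv\rangle .
\]
For $\bar w\in T^{0,1}Z$ and basic sections $u,u_1,u_2$, we compute
\begin{align*}
\Omega(\bar w,\,\partial_u-\theta u)
&=\bar w\,m(u)+\omega_Z(\theta u,\bar w)=0,\\
\Omega(\partial_{u_1}-\theta u_1,\,\partial_{u_2}-\theta u_2)
&=(\theta u_2)\,m(u_1)-(\theta u_1)\,m(u_2)=0 .
\end{align*}
By \eqref{eq:T01}, the closed real form $\Omega$ is of type $(1,1)$.
It restricts to $\omega_Z$ on every slice $\{v\}\times\tZ$.

Again by \eqref{eq:T01}, $dv$ is complex linear for $\cP(z)$. So the closed form
$v^*\sigma$ on $X(\cD)$ is a semipositive $(1,1)$-form, and its kernel is
exactly the tangent space of the slices. By compactness, $\Omega+C\,v^*\sigma$
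is K\"ahler for large $C$. Its class is $[\omega_Z]+C[v^*\sigma]$.

If $\cD$ is projective, choose $[\omega_Z]$ and $C$ rational. The class
$[v^*\sigma]$ comes from the group cocycle
$((\lambda,\gamma),(\lambda',\gamma'))\mapsto
\frac12\sigma(\lambda,\rho(\gamma)\lambda')$ of $\Lambda\rtimes\Gamma_0$, so it
is rational too. Kodaira's embedding theorem finishes the proof. \qed

\subsection{Proof of Corollary C}

Let $\cD$ be given by Theorem A. For $t\in\C$, replacing $\theta$ by $t\theta$
gives a datum $\cD_t$. The construction of Section~\ref{ss:models} is
holomorphic in $t$. So the pairs $(X(\cD_t),f_{\cD_t})$ form a smooth proper
family over $\C$, and its fibers are K\"ahler by Theorem B.
The fiber at $1$ is the cover $X'=X(\cD)$ with the lift of $f$.
The fiber at $0$ is $A$ with the isogeny $(M,g)$.
As a smooth manifold with a self-map, every fiber is
$(V\times\tZ)/(\Lambda\rtimes\Gamma_0)$ with
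$(v,z)\mapsto(Mv,\tilde gz)$. Finally, Hodge numbers are constant in a smooth
family of compact K\"ahler manifolds. \qed

\begin{thebibliography}{BDPP}

\bibitem[BM]{BM} E.~Bierstone and P.~Milman, Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local invariant,
Invent. Math. \textbf{128} (1997).

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell,
The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[C1]{Ca81} F.~Campana, Cor\'eduction alg\'ebrique d'un espace analytique
faiblement k\"ahl\'erien compact, Invent. Math. \textbf{63} (1981).

\bibitem[C2]{Ca92} F.~Campana, Connexit\'e rationnelle des vari\'et\'es de Fano,
Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

\bibitem[De]{De} J.-P.~Demailly, On the Frobenius integrability of certain
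holomorphic $p$-forms, in: Complex Geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[FW]{FW} B.~Farb and S.~Weinberger, Isometries, rigidity and universal
covers, Ann. of Math. \textbf{168} (2008).

\bibitem[Fk]{Fk} A.~Fujiki, On automorphism groups of compact K\"ahler
manifolds, Invent. Math. \textbf{44} (1978).

\bibitem[F1]{F02} Y.~Fujimoto, Endomorphisms of smooth projective $3$-folds with
non-negative Kodaira dimension, Publ. RIMS \textbf{38} (2002), 33--92.

\bibitem[F2]{F18} Y.~Fujimoto, \'Etale endomorphisms of $3$-folds. I,
Osaka J. Math. \textbf{55} (2018), 195--257.

\bibitem[F3]{F25} Y.~Fujimoto, \'Etale endomorphisms of $3$-folds. IV,
Publ. RIMS \textbf{61} (2025), 153--232.

\bibitem[FN]{FN} Y.~Fujimoto and N.~Nakayama, Endomorphisms of smooth projective
$3$-folds with nonnegative Kodaira dimension, II, J. Math. Kyoto Univ.
\textbf{47} (2007), 79--114.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris and J.~Starr, Families of rationally
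connected varieties, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Ho]{Ho} G.~Hochschild, The Structure of Lie Groups, Holden-Day, 1965.

\bibitem[HP]{HP} A.~H\"oring and T.~Peternell, Non-algebraic compact K\"ahler
threefolds admitting endomorphisms, arXiv:0907.3558.

\bibitem[Iv]{Iv} S.~Ivashkovich, Extension properties of meromorphic mappings
with values in non-K\"ahler complex manifolds, Ann. of Math. \textbf{160} (2004).

\bibitem[Ko]{Ko} J.~Koll\'ar, Shafarevich maps and plurigenera of algebraic
varieties, Invent. Math. \textbf{113} (1993).

\bibitem[Kz]{Kz} S.~Ko{\l}odziej, The complex Monge--Amp\`ere equation,
Acta Math. \textbf{180} (1998); The Monge--Amp\`ere equation on compact K\"ahler
manifolds, Indiana Univ. Math. J. \textbf{52} (2003).

\bibitem[Li]{Li} D.~Lieberman, Compactness of the Chow scheme: applications to
automorphisms and deformations of K\"ahler manifolds, Lecture Notes in Math.
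\textbf{670}, Springer, 1978.

\bibitem[vL]{vL} W.~van Limbeek, Towers of regular self-covers and linear
endomorphisms of tori, arXiv:1609.06605.

\bibitem[LPT]{LPT} F.~Loray, J.~V.~Pereira and F.~Touzet, Singular foliations
with trivial canonical class, Invent. Math. \textbf{213} (2018).

\bibitem[Lu]{Lu} Y.-C.~Lu, Holomorphic mappings of complex manifolds,
J. Differential Geom. \textbf{2} (1968).

\bibitem[Na]{Na} N.~Nakayama, Ruled surfaces with non-trivial surjective
endomorphisms, Kyushu J. Math. \textbf{56} (2002).

\bibitem[NZ]{NZ} N.~Nakayama and D.-Q.~Zhang, Building blocks of \'etale
endomorphisms of complex projective manifolds, Proc. London Math. Soc.
\textbf{99} (2009); arXiv:0903.3729.

\bibitem[OAI]{OAI} OpenAI, Log abundance in characteristic zero, preprint,
September 2026.

\bibitem[Ou]{Ou} W.~Ou, A characterization of uniruled compact K\"ahler
manifolds, arXiv:2501.18088.

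\bibitem[Ra]{Ra} M.~S.~Raghunathan, Discrete Subgroups of Lie Groups,
Springer, 1972.

\bibitem[Si]{Si} Y.-T.~Siu, Every Stein subvariety admits a Stein neighborhood,
Invent. Math. \textbf{38} (1976).

\bibitem[Va]{Va} J.~Varouchas, K\"ahler spaces and proper open morphisms,
Math. Ann. \textbf{283} (1989).

\bibitem[Zu]{Zu} S.~Zucker, Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
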